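\documentclass[a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

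\title{On the line-tension limit of multi-slip Peierls--Nabarro elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The inertial equation of motion of curved dislocations is derived from the Peierls--Nabarro model with three-dimensional anisotropic elasticity and vector-valued slip. For data of logarithmic energy without macroscopic waves, we show on any time interval that the limit contains a varifold whose Burgers vectors belong to the lattice. For well-prepared data, we prove convergence to the line-tension dynamics as long as the lines are smooth, disjoint, subsonic and stable against splitting and faceting.
\end{abstract}

\section{Introduction}

A dislocation is the edge of a region in which two halves of a crystal have slipped by a lattice vector. Let $\T^2=\R^2/\mathbb Z^2$ be the slip plane and $\Omega=\T^2\times(\R\setminus\{0\})$ the elastic body around it, with coordinates $(x,z)$. Its state at time $t$ is a \emph{displacement} $u(t):\Omega\to\R^3$, whose jump $\ph=[u]:=u|_{z=0+}-u|_{z=0-}$ is called the \emph{slip}. In the Peierls--Nabarro model the two halves are held together by a misfit energy $\eps^{-1}W(\ph)$. Here $W$ vanishes on the lattice $\B$ of Burgers vectors and $\eps$ is the relative width of a dislocation core. With $\Lambda:=|\log\eps|$, the balance of momentum is
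\begin{equation}\tag{PN}\label{PN}
\begin{aligned}
\varrho(\partial_{tt}u+\gamma\partial_tu)&=\dv\C\nabla u&&\text{in }\Omega,\\
(\C\nabla u)e_3+\Lambda f&=\eps^{-1}W'(\ph)&&\text{on }\{z=0\pm\}.
\end{aligned}
\end{equation}
In this system $\varrho$ is the density, $\C$ the elasticity tensor, $\Lambda f$ an applied traction and $\gamma\ge0$ a friction rate. The undamped case $\gamma=0$ is included.

A dislocation has energy of order $\Lambda$ per unit length, so one expects a model for lines as $\eps\to0$. In the \emph{static} case this is well understood. Following Alberti, Bouchitt\'e and Seppecher \cite{ABS}, Garroni and M\"uller \cite{GM} obtained an anisotropic line tension as the $\Gamma$-limit for scalar slip. Conti, Garroni and M\"uller \cite{CGM} treated the vector-valued model of \cite{KCO}, in which a line may lower its energy by splitting and by forming microstructure. In the \emph{overdamped} scalar case the limit is a curvature flow, see Imbert and Souganidis \cite{IS} and Patrizi and Vaughan \cite{PV}. Their proofs use the comparison principle. For a related result in a simplified elastic model, see \cite{FGW}.

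In the \emph{inertial} case, the physical theory regards a dislocation as a string with a mass and a tension, both of order $\Lambda$. This picture underlies the theory of Granato and L\"ucke \cite{GL}. Formal derivations from elastodynamics were given by Eshelby \cite{Esh} for straight lines and by Kosevich \cite{Kos} and Lund \cite{Lund} for loops. The dynamic Peierls--Nabarro equation and its anisotropic kernel are studied in \cite{Pel,PJC}.

The expected law involves the \emph{prelogarithmic Lagrangian} $L_b$ of a straight dislocation in uniform motion. If $d$ is the signed distance to a line with Burgers vector $b$, the law is
\begin{equation}\tag{LT}\label{LT}
\dv_{t,x}\big(\nabla L_b(\nabla_{t,x}d)\big)+\gamma\,\partial_\omega L_b(\nabla_{t,x}d)+f\cdot b=0\qquad\text{on }\{d=0\},
\end{equation}
where $\omega$ is the first argument of $L_b$. This is a quasilinear wave equation whose mass and tension depend on the orientation and the speed of the line. We are not aware of a published proof that it follows from three-dimensional elastodynamics.

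The closest rigorous result for a hyperbolic problem is due to Jerrard \cite{Jer}. He showed that defects of semilinear wave equations follow timelike minimal surfaces, by estimating the energy in a frame that moves with the defect. Bellettini, Novaga and Orlandi \cite{BNO} proposed a conditional varifold limit for the same equations. Those equations are Lorentz invariant, so a moving defect is a boosted static one. Elasticity has several wave speeds and no such symmetry. Moreover, a slip with values in $\R^3$ has many ways of passing between two lattice points.

We prove that \eqref{PN} converges to \eqref{LT} for arbitrary anisotropy and an arbitrary lattice (Theorem~\ref{thm:main}). The limiting motion has to be smooth and to satisfy an algebraic stability condition. In an isotropic material this condition holds for all Poisson ratios, all orientations and all shortest Burgers vectors, up to a speed that does not depend on $\eps$. Nothing needs to be known about the core profile.

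The argument has three parts. First, we pass to the limit in the balance of energy and pseudomomentum, using the H-measures of Tartar \cite{Tar} and G\'erard \cite{Ger} in the variables $(t,x)$. At subsonic frequencies the bulk equation is elliptic, and all fluxes are determined by the H-measure of the slip.

Second, we show that this H-measure dominates a varifold with Burgers vectors in $\B$. That a slip of logarithmic energy is essentially one-dimensional on most scales is an idea of \cite{CGM}. We implement it by averaging blow-ups over logarithmic scales, as is done for tangent measure distributions \cite{MP}. The scaling of the average forces equality in a triangle inequality, and this leaves only planar jumps.

Third, we compare the varifold with a solution of \eqref{LT}. We use the energy in a moving frame, as in \cite{Jer}, minus a calibration of the kind used in \cite{JS,FLS}. The first two parts need no preparation of the lines and hold for all times:
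\[
\eqref{PN}\ \xrightarrow[\ \text{Thm.~\ref{thm:general}}\ ]{\ \eps\to0\ }\ \text{lattice varifold and defect measures}\ \xrightarrow[\ \text{Thm.~\ref{thm:main}}\ ]{\ \text{well-prepared data}\ }\ \eqref{LT}.
\]

\section{Modeling and background on line tension}

We fix $t_*>0$ and write $y=(t,x)\in Q:=(0,t_*)\times\T^2$, with dual variable $\xi=(\omega,k)$. Greek indices run over $0,1,2$ and are summed when repeated. The positive constants $c_0$ and $C$ may change from line to line and do not depend on $\eps$. Throughout, $\eps$ runs through a sequence tending to zero.

\subsection{Assumptions on the material and the load}

The slip is often constrained to a direction or to the slip plane. To include these models we let it take values in a subspace $\mathcal S\subset\R^3$; the form \eqref{PN} corresponds to $\mathcal S=\R^3$. We assume the following.
\begin{enumerate}
\item[(i)] The coefficients $\varrho>0$, $\gamma\ge0$ and $\C$ are constant. The tensor $\C$ has the major and minor symmetries and is positive definite on symmetric matrices.
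\item[(ii)] $\B$ is a discrete subgroup of $\mathcal S$. We put $\B':=\B\setminus\{0\}$.
\item[(iii)] $W\in C^2(\mathcal S)$ has bounded second derivatives, vanishes on $\B$, and satisfies $W\ge c_0\dist^2(\cdot,\B)$.
\item[(iv)] $f\in C^\infty(\overline Q;\mathcal S)$.
\end{enumerate}
Let $\mathcal U:=\{u\in H^1(\Omega;\R^3):[u]\in\mathcal S\text{ a.e.}\}$. The energy is
\[
\E(t):=\int_\Omega\tfrac\varrho2|\partial_tu|^2+\tfrac12\C\nabla u:\nabla u\dd x\dd z+\frac1\eps\int_{\T^2}W(\ph)\dd x .
\]
By Korn's inequality in a half-space it controls $\|\nabla u\|_{L^2(\Omega)}^2$. We write $\bar\nabla u=(\partial_tu,\nabla u)\in\R^{3\times4}$ and define the symmetric operator $\A$ by
\[
\A\bar\nabla u:\bar\nabla\zeta:=\C\nabla u:\nabla\zeta-\varrho\,\partial_tu\cdot\partial_t\zeta .
\]

\begin{definition}[Weak solution to the Peierls--Nabarro problem (PN)]
Let $u^0\in\mathcal U$ and $u^1\in L^2(\Omega;\R^3)$. A function $u\in L^\infty(0,t_*;\mathcal U)\cap W^{1,\infty}(0,t_*;L^2)$ with $u(0)=u^0$ is a weak solution if
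\begin{equation}\label{weak}
\int_0^{t_*}\!\!\int_\Omega\A\bar\nabla u:\bar\nabla\zeta+\gamma\varrho\,\partial_tu\cdot\zeta+\int_Q\big(\eps^{-1}W'(\ph)-\Lambda f\big)\cdot[\zeta]=\int_\Omega\varrho u^1\cdot\zeta(0)
\end{equation}
for all $\zeta\in L^2(0,t_*;\mathcal U)\cap H^1(0,t_*;L^2)$ with $\zeta(t_*)=0$, and if for almost all $t$
\begin{equation}\label{energy}
\E(t)-\Lambda\int_{\T^2}f(t)\cdot\ph(t)\le\E(0)-\Lambda\int_{\T^2}f(0)\cdot\ph(0)-\Lambda\int_0^t\!\!\int_{\T^2}\partial_tf\cdot\ph .
\end{equation}
\end{definition}

Weak solutions exist for all data and all $t_*$ by the Galerkin method, since $W'$ is Lipschitz and the trace map into $L^2(Q)$ is compact. The pair $(u,\partial_tu)$ is weakly continuous in $\mathcal U\times L^2$. Hence \eqref{energy} holds for every $t$, and it implies strong continuity at $t=0$.

For $U\in\R^{3\times4}$ with columns $U_0,U_1,U_2,U_z$, consider the quadratic forms
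\[
\mathfrak t^\alpha_\beta(U):=\tfrac12(\A U:U)\,\delta^\alpha_\beta-(\A U)_\alpha\cdot U_\beta,\qquad\mathfrak p_\beta(U):=\varrho\,U_0\cdot U_\beta .
\]
The rescaled \emph{energy-momentum tensor} and the corresponding friction term are the functions on $Q$ given by
\[
(T_\eps)^\alpha_\beta:=\frac1\Lambda\int_\R\mathfrak t^\alpha_\beta(\bar\nabla u)\dd z+\frac{W(\ph)}{\eps\Lambda}\delta^\alpha_\beta,\qquad(P_\eps)_\beta:=\frac1\Lambda\int_\R\mathfrak p_\beta(\bar\nabla u)\dd z .
\]
In particular $\int_{\T^2}(T_\eps)^0_0=\E/\Lambda$. Real quadratic forms are always extended to complex arguments as Hermitian forms.

\subsection{The prelogarithmic Lagrangian}

Let $\mathcal W$ be the space of complex vector fields $w\in H^1(\R\setminus\{0\})$ with $[w]\in\mathcal S+i\mathcal S$. Put
\[
\nabla_\xi w:=(iw\otimes\xi,\,w'),\qquad B_\xi(w,\zeta):=\int_\R\A\nabla_\xi w:\overline{\nabla_\xi\zeta}\dd z .
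\]
The \emph{subsonic cone} $\OO$ is the set of $\xi\ne0$ for which $B_\xi$ is coercive on $\mathcal W$. It is open, and by Korn's inequality it contains all $(0,k)$ with $k\ne0$. Decreasing $|\omega|$ does not lead out of $\OO$. For $\mathcal S=\R^3$ and isotropic $\C$, it is the set where $|\omega|/|k|$ is below the Rayleigh speed.

For $\xi\in\OO$, let $G_\xi s$ be the minimizer of $B_\xi(w,w)$ subject to $[w]=s$. We define the Hermitian operator $L(\xi)$ by
\[
2\pi\,\bar s\cdot L(\xi)s:=B_\xi(G_\xi s,G_\xi s).
\]
Lemma~\ref{lem:symbol} shows that it is real and smooth in $\xi$. For $b\in\B$ we set
\[
S^\alpha_\beta(\xi):=L(\xi)\delta^\alpha_\beta-\xi_\beta\,\partial_{\xi_\alpha}L(\xi),\qquad L_b:=b\cdot Lb,\qquad(S_b)^\alpha_\beta:=b\cdot S^\alpha_\beta b .
\]
A velocity $v\in\R^2$ is \emph{subsonic} if $(-v\cdot k,k)\in\OO$ for all $k\ne0$. In a frame moving with such a velocity, the line energy is
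\[
\psi_v(b,k):=b\cdot\Psi_v(k)b,\qquad\text{where }\Psi_v(k):=L(-v\cdot k,k),\quad\Psi_v(0):=0 .
\]

\subsection{The line-tension problem}

\begin{definition}[Classical solution to the line-tension problem (LT)]
Let $\Gamma_t\subset\T^2$ be a finite union of disjoint smooth embedded closed curves, depending smoothly on $t\in[0,t_*]$, with unit normal $\nu$ and normal velocity $c$. Put $\Sigma:=\bigcup_t\{t\}\times\Gamma_t$. Let $d(t,\cdot)$ be the signed distance to $\Gamma_t$, increasing in the direction $\nu$, so that $\nabla_yd=n:=(-c,\nu)$ on $\Sigma$. Let $\ph_*:\overline Q\to\B$ be locally constant off $\Sigma$, with jump $b_*\in\B'$ in the direction $\nu$. We call $\ph_*$ a classical solution if \eqref{LT} holds on each component of $\Sigma$ with $b=b_*$.
\end{definition}

Different curves may have different Burgers vectors. With $N:=n/|n|$ we have $D\ph_*=b_*\otimes N\,\mathcal H^2|_\Sigma$.

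To recognize the string model, evaluate $\nabla^2L_b:\nabla_y^2d$ in the frame $(1,c\nu)$, $(0,\nu^\perp)$, $(0,\nu)$. Then \eqref{LT} becomes
\begin{equation}\label{string}
M\dot c-2J\,\partial_\ell c+\Theta\kappa+\gamma\,\partial_\omega L_b(n)+f\cdot b=0 .
\end{equation}
Here $\dot c$ is the normal time derivative, $\ell$ is arc length in the direction $\nu^\perp$, $\kappa=\dv\nu$ is the curvature, and
\[
M:=-\partial_\omega^2L_b(n),\qquad J:=\partial_\omega(\nu^\perp\!\cdot\nabla_k)L_b(n),\qquad\Theta:=(\nu^\perp\!\cdot\nabla_k)^2L_b(n).
\]
Thus $M$ is the effective mass and $\Theta$ the line tension.

Already in statics, a line keeps its shape only if it cannot gain energy by splitting or faceting \cite{CGM}. We exclude this by the following condition.

\begin{definition}[Stability]\label{def:stable}
A triple $(b_*,\nu,c)$ is \emph{stable} if $v=c\nu$ is subsonic, $\Theta>0$, and there is a linear map $p:\R^2\to\mathcal S$ such that
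\begin{equation}\label{stable}
\psi_v(b,k)\ge b\cdot pk\qquad\text{for all }b\in\B',\ |k|=1,
\end{equation}
with equality exactly for $(b,k)=\pm(b_*,\nu)$. A classical solution is stable if its triple is stable at every point of $\Sigma$.
\end{definition}

\section{Auxiliary results}

\subsection{Properties of the prelogarithmic Lagrangian}

\begin{lemma}[Fluxes of a subsonic mode]\label{lem:symbol}
The maps $G_\xi$ and $L(\xi)$ are smooth on $\OO$. We have $G_{\tau\xi}s=(G_\xi s)(\tau\,\cdot)$ for $\tau>0$ and $G_{-\xi}\bar s=\overline{G_\xi s}$. The operator $L$ is real, positive definite, even, homogeneous of degree one and nonincreasing in $|\omega|$. Moreover $\partial_\omega^2L_b<0$ for $b\ne0$, and
\begin{equation}\label{fluxes}
\int_\R\mathfrak t^\alpha_\beta(\nabla_\xi G_\xi s)\dd z=\pi\,\bar s\cdot S^\alpha_\beta(\xi)s,\qquad\int_\R\mathfrak p_\beta(\nabla_\xi G_\xi s)\dd z=-\pi\xi_\beta\,\bar s\cdot\partial_\omega L(\xi)s .
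\end{equation}
\end{lemma}

\begin{proof}
Smoothness and positivity follow from the Lax--Milgram lemma. Rescaling $z$ and conjugating give the two formulas for $G$ and the homogeneity. The map $w\mapsto-\overline{w(-\,\cdot)}$ preserves $B_\xi(w,w)$ and conjugates the jump. Hence $L$ is real, and then also even.

Fix $\xi$ and $w=G_\xi s$. The function $\xi'\mapsto B_{\xi'}(w,w)$ touches $\xi'\mapsto2\pi\bar s\cdot L(\xi')s$ from above at $\xi$. It depends on $\omega'$ only through $-\varrho\omega'^2\|w\|_{L^2}^2$. This gives the monotonicity and $\partial^2_\omega L_b<0$. Comparing first derivatives gives
\[
\pi\,\bar s\cdot\partial_{\xi_\alpha}L\,s=\operatorname{Re}\int_\R(\A\nabla_\xi w)_\alpha\cdot\overline{iw}\dd z,
\]
and \eqref{fluxes} follows.
\end{proof}

\begin{lemma}[Energy in a moving frame]\label{lem:frame}
Let $v$ range over a compact set of subsonic velocities and put $V=(1,v)$. Then for all $\xi\ne0$ and all $w\in\mathcal W$, with $s=[w]$,
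\[
\int_\R\mathfrak t^0_\beta(\nabla_\xi w)V^\beta\dd z\ge\pi\,\bar s\cdot\Psi_v(k)s+c_0\frac{(\xi\cdot V)^2}{|\xi|^2}\|\nabla_\xi w\|^2_{L^2}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $|\xi|=1$, and by continuity $k\ne0$. Let $\xi'=(-v\cdot k,k)$, $w_1=G_{\xi'}s$ and $w_0=w-w_1$. Completing the square shows that the left-hand side equals
\[
\tfrac12B_{\xi'}(w,w)+\tfrac\varrho2(\xi\cdot V)^2\|w\|^2=\pi\,\bar s\cdot\Psi_v(k)s+e,\qquad e:=\tfrac12B_{\xi'}(w_0,w_0)+\tfrac\varrho2(\xi\cdot V)^2\|w\|^2 .
\]
By scaling and compactness, $\|w_0'\|^2+|k|^2\|w_0\|^2\le Ce$. Since $w_1$ lies in a finite-dimensional space, we also have $\|w_1'\|\le C|k|\|w_1\|$. Hence $\|w'\|^2\le C(e+\|w\|^2)$, and so $(\xi\cdot V)^2(\|w'\|^2+\|w\|^2)\le Ce$.
\end{proof}

\subsection{Properties of stable lines}

\begin{lemma}[Uniform stability]\label{lem:uniform}
Stability is an open condition on $(\nu,c)$. For a stable classical solution there is a smooth choice $\bar p$ of the map $p$ on $\Sigma$ such that, with $\bar v=c\nu$,
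\begin{equation}\label{uniform}
\bar p^{\top}b_*=\nabla_k\psi_{\bar v}(b_*,\nu),\qquad\psi_{\bar v}(b,k)-b\cdot\bar pk\ge c_0|b|^2\min_\pm\min\big\{1,|(b,k)\mp(b_*,\nu)|^2\big\}
\end{equation}
for all $b\in\B'$ and $|k|=1$.
\end{lemma}

\begin{proof}
At a stable triple, \eqref{stable} and homogeneity give $p^\top b_*=\nabla_k\psi_v(b_*,\nu)$. For $(\nu',c')$ near $(\nu,c)$ put
\[
p':=p+|b_*|^{-2}\,b_*\otimes\big(\nabla_k\psi_{c'\nu'}(b_*,\nu')-p^\top b_*\big).
\]
Then $k\mapsto\psi_{c'\nu'}(b_*,k)-b_*\cdot p'k$ vanishes at $\nu'$ together with its gradient. Since $\Theta>0$, the inequality in \eqref{uniform} holds in a fixed neighborhood of $\pm(b_*,\nu)$. It holds for large $|b|$ because $\psi\ge c_0|b|^2$. The remaining pairs $(b,k)$ form a compact set, on which strict inequality persists. Both conditions in \eqref{uniform} are preserved by convex combinations of $\bar p$, so a partition of unity on $\Sigma$ completes the proof.
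\end{proof}

\begin{proposition}[Isotropic materials]\label{prop:iso}
Let $\C$ be isotropic, let $\B\subset\R^2\times\{0\}$, and let $b_*$ be a shortest element of $\B'$. There is $c_*>0$ such that $(b_*,\nu,c)$ is stable for all $\nu$ and all $|c|<c_*$.
\end{proposition}

\begin{proof}
By openness and compactness it suffices to treat $c=0$. Let $\mu_0$ be the shear modulus, $\nu_P\in(-1,\frac12)$ the Poisson ratio, and $a:=\nu_P/(1-\nu_P)\in(-\frac12,1)$. The classical energy of a straight dislocation \cite{HL} is
\[
\psi_0(b,k)=\frac{\mu_0}{4\pi}\big(|b|^2+a(b\cdot k)^2\big),\qquad|k|=1 .
\]
It gives $\Theta=\frac{\mu_0}{4\pi}\big((1+2a)|b_*|^2-3a(b_*\cdot\nu)^2\big)$, which is positive for all $\nu$. Hence $X:=\nabla_k\psi_0(b_*,\nu)$ satisfies $|X\cdot k|\le\psi_0(b_*,k)$, with equality only for $k=\pm\nu$.

Take $p=|b_*|^{-2}b_*\otimes X$. If $b\in\B'$ and $b\ne\pm b_*$, then $|b\mp b_*|\ge|b_*|$, that is, $2|b\cdot b_*|\le|b|^2$. Therefore
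\[
b\cdot pk\le\frac{|b|^2}{2|b_*|^2}\,\psi_0(b_*,k)<\psi_0(b,k),
\]
because $\max\{1,1+a\}<2\min\{1,1+a\}$.
\end{proof}

\begin{proposition}[Local solvability of (LT)]\label{prop:local}
Let a slip $\ph_*(0)$ with smooth disjoint embedded jump curves and a smooth normal velocity be given, and assume that all its triples are stable. Then a stable classical solution with these data exists for some $t_*>0$.
\end{proposition}

\begin{proof}
Write each curve as a normal graph of height $h(t,\ell)$ over its initial position. Then \eqref{string} is a scalar quasilinear equation on a circle. At $t=0$ its principal part is $Mh_{tt}-2Jh_{t\ell}-\Theta h_{\ell\ell}$, with $M,\Theta>0$. Strictly hyperbolic quasilinear equations with smooth data have smooth local solutions \cite[Section~6.4]{Hor}. Embeddedness and stability persist for a short time.
\end{proof}

\section{Balance laws and a-priori estimates}

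Whenever Fourier coefficients or translations in $y$ are used, we extend $u$ evenly and $2t_*$-periodically in time. It is then an $H^1$ function on $\T^3\times(\R\setminus\{0\})$, where $\T^3:=(\R/2t_*\mathbb Z)\times\T^2$, and $\ph\in H^{1/2}(\T^3)$. The equation is used only in $Q$.

\begin{lemma}[Balance of energy and pseudomomentum]\label{lem:balance}
For every weak solution and every $V\in C_c^\infty([0,t_*)\times\T^2;\R^3)$,
\[
\int_Q(T_\eps)^\alpha_\beta\partial_\alpha V^\beta-\gamma P_\eps\cdot V-\ph\cdot\partial_\beta(fV^\beta)\dd y+\int_{\T^2}\Big[(T_\eps)^0_\beta V^\beta-\ph\cdot fV^0\Big]_{t=0}\dd x=0 .
\]
\end{lemma}

\begin{proof}
First let $V$ have compact support in $Q$. Denote by a superscript $r$ the mollification in $y$ with an even kernel of radius $r$. We test \eqref{weak} with $(V^\beta\partial_\beta u^r)^r$. After an integration by parts in $y$, the first term equals $-\iint\mathfrak t^\alpha_\beta(\bar\nabla u^r)\partial_\alpha V^\beta$. This term and those containing $\gamma$ and $f$ converge as $r\to0$.

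The difference $W'(\ph)^r-W'(\ph^r)$ is bounded in $H^{1/2}$ and tends to zero in $L^2$, while $V^\beta\partial_\beta\ph^r$ converges strongly in $H^{-1/2}$. Hence
\[
\lim_{r\to0}\int_QW'(\ph)^r\cdot V^\beta\partial_\beta\ph^r=\lim_{r\to0}\int_QV^\beta\partial_\beta W(\ph^r)=-\int_QW(\ph)\dv V .
\]
This proves the identity for such $V$. The general case follows by a cut-off in time and the strong continuity at $t=0$.
\end{proof}

From now on $u_\eps$ are weak solutions with slips $\ph_\eps$, and their data satisfy
\begin{equation}\label{data}
\E_\eps(0)\le C\Lambda,\qquad\ph_\eps(0)\to\ph^0\text{ in }L^1(\T^2),\qquad\|u^0_\eps\|_{L^2}+\|u^1_\eps\|_{H^{-1}(\T^2\times\R)}=o(\Lambda^{1/2}).
\end{equation}
The last condition excludes waves of macroscopic length with energy of order $\Lambda$. Short waves of that energy are allowed.

Let $\tilde\ph_\eps$ be a measurable choice of a point of $\B$ nearest to $\ph_\eps$. Then
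\begin{equation}\label{round}
\|\ph_\eps(t)-\tilde\ph_\eps(t)\|_{L^2}^2\le C\eps\,\E_\eps(t),\qquad\text{and}\qquad|b|\le C|b|^2\quad\text{for }b\in\B .
\end{equation}

We write $\delta_ag:=g(\cdot+a)-g$ and use two forms of the trace theorem. The first is $\|[u]\|_{L^2}^2\le C\|u\|_{L^2}\|\partial_zu\|_{L^2}$. The second is
\begin{equation}\label{trace}
\int_0^\infty\|\delta_{re}\ph\|_{L^2(O_r)}^2\frac{\dd r}{r^2}\le C\int_{O\times\R}|\partial_eu|^2+|\partial_zu|^2 .
\end{equation}
Here $O$ is $\T^3$, a time slab or a time slice, $e$ is a unit vector tangent to $O$, and $O_r=\{y:[y,y+re]\subset O\}$. To see \eqref{trace}, join $y$ to $y+re$ by a path at height $\pm z$ and average over $z\in(0,r)$. This gives $\|\delta_{re}\ph\|\le C\int_{-r}^r\|(\partial_eu,\partial_zu)(\cdot,z)\|_{L^2(O)}\dd z$, and Hardy's inequality applies.

\begin{proposition}[Uniform bounds and compactness]\label{prop:compact}
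We have $\sup_t\E_\eps(t)\le C\Lambda$ and
\begin{equation}\label{nolong}
\sup_t\big(\|u_\eps(t)\|_{L^2(\Omega)}^2+\|\ph_\eps(t)\|^2_{L^2(\T^2)}\big)=o(\Lambda).
\end{equation}
Along a subsequence, $\ph_\eps(t)$ and $\tilde\ph_\eps(t)$ converge in $L^1(\T^2)$, uniformly in $t$. The limit $\ph$ has values in $\B$, belongs to $\operatorname{Lip}([0,t_*];L^1)\cap L^\infty(0,t_*;BV)$, and satisfies $\ph(0)=\ph^0$.
\end{proposition}

\begin{proof}
\emph{Step 1 (a rough bound).} By \eqref{energy},
\begin{equation}\label{rough}
\E_\eps(t)\le C\Lambda\big(1+\sup_{t'\le t}\|\ph_\eps(t')\|_{L^1}\big).
\end{equation}
Let $\bar\E:=\sup_t\E_\eps(t)$. By the first trace inequality, a shift of length $r$ in time or space changes $\ph_\eps(t)$ by at most $C(r\bar\E)^{1/2}$ in $L^2(\T^2)$. Thus $\bar\E\le C\Lambda(1+\bar\E^{1/2})$, and so $\bar\E\le C\Lambda^2$. By \eqref{round}, a shift of length at most $\eps^{1/4}$ changes $\tilde\ph_\eps(t)$ by at most $C\eps^{1/4}\Lambda^2$ in $L^1(\T^2)$.

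\emph{Step 2 (time increments).} Let $t_2-t_1>\eps^{1/4}$. The interval $(\eps^{1/2},\eps^{1/4})$ has measure $\Lambda/4$ with respect to $\dd r/r$. By \eqref{trace} and \eqref{round}, it contains an $r$ with
\[
\frac1r\int_{t_1}^{t_2-r}\|\tilde\ph_\eps(t+r)-\tilde\ph_\eps(t)\|_{L^1}\dd t\le\frac C\Lambda\int_{t_1}^{t_2}\E_\eps+C\eps^{1/2}\Lambda^2 .
\]
The left-hand side bounds the distance between the averages of $\tilde\ph_\eps$ over $(t_1,t_1+r)$ and over $(t_2-r,t_2)$. With Step 1 we obtain, for all $t_1<t_2$,
\[
\|\ph_\eps(t_2)-\ph_\eps(t_1)\|_{L^1}\le\frac C\Lambda\int_{t_1}^{t_2}\E_\eps+C\eps^{1/4}\Lambda^2 .
\]
Now \eqref{rough} and Gronwall's lemma give $\bar\E\le C\Lambda$. The right-hand side above is therefore at most $C|t_2-t_1|+o(1)$.

\emph{Step 3 (space increments).} Fix $t$ and a unit vector $e\in\R^2$. As in Step 2, there is $r\in(\eps^{1/2},\eps^{1/4})$ with $\|\delta_{re}\tilde\ph_\eps(t)\|_{L^1}\le Cr$. Dividing a shift into steps of length $r$ and a remainder gives $\|\delta_a\tilde\ph_\eps(t)\|_{L^1}\le C|a|+o(1)$, uniformly in $t$ and $a\in\R^2$. The theorems of Kolmogorov--Riesz and Arzel\`a--Ascoli yield the asserted convergence and the regularity of $\ph$.

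\emph{Step 4 (long waves).} As a distribution on $(0,t_*)\times\T^2\times\R$, the function $u_\eps$ solves the linear elastic wave equation with friction $\gamma$ and source $-\dv\C(\ph_\eps\otimes e_3\,\delta_{\{z=0\}})$. The source is bounded in $L^\infty(0,t_*;H^{-3})$. By \eqref{data} and the energy estimate for this constant-coefficient system, $\sup_t\|u_\eps\|_{H^{-2}}=o(\Lambda^{1/2})$. Also $\sup_t\|u_\eps\|_{H^{1/4}(\T^2\times\R)}\le C\sup_t\|u_\eps\|_{H^1(\Omega)}\le C\Lambda^{1/2}$. Interpolation and the first trace inequality give \eqref{nolong}.
\end{proof}

\section{Passing to the limit for general data}

In this section we assume only \eqref{data}, and subsequences are not relabeled. For a measure on the product of $Q$ with another space, $\langle\cdot\rangle$ denotes its projection to $Q$.

\subsection{H-measures of the displacement and the slip}

For $\eta\in C_c^\infty(Q)$, let $w_\xi\in\mathcal W$ be the Fourier coefficients of $w:=\Lambda^{-1/2}\eta u_\eps$ on $\T^3$, normalized so that Parseval's identity holds. Put $s_\xi:=[w_\xi]$.

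\begin{lemma}[Low and subsonic frequencies]\label{lem:local}
For every $R>0$ and every compact set $K\subset\OO\cap S^2$,
\[
\sum_{|\xi|\le R}\|w_\xi\|_{H^1}^2\to0,\qquad\sum_{\xi/|\xi|\in K}\|\nabla_\xi(w_\xi-G_\xi s_\xi)\|_{L^2}^2\to0 .
\]
\end{lemma}

\begin{proof}
Let $\zeta\in H^1(\T^3\times\R)$, so that $\zeta$ has no jump. Testing \eqref{weak} with $\eta\bar\zeta$ and using \eqref{nolong} gives
\begin{equation}\label{localeq}
\Big|\sum_\xi B_\xi(w_\xi,\zeta_\xi)\Big|\le o(1)\|\bar\nabla\zeta\|_{L^2}+C\|\zeta\|_{L^2}.
\end{equation}
First take $\zeta_\xi=w_\xi-s_\xi e^{-z}1_{\{z>0\}}$ for $|\xi|\le R$, and $\zeta_\xi=0$ otherwise. By \eqref{nolong}, $\sum\|w_\xi\|_{L^2}^2+|s_\xi|^2\to0$. Hence \eqref{localeq} reduces to $\sum_{|\xi|\le R}\int\C(w'_\xi\otimes e_3):(\bar w'_\xi\otimes e_3)\dd z\to0$, which proves the first claim.

Next take $\zeta_\xi=w_\xi-G_\xi s_\xi$ for $|\xi|>R$ with $\xi/|\xi|\in K$, and $\zeta_\xi=0$ otherwise. Then $B_\xi(w_\xi,\zeta_\xi)=B_\xi(\zeta_\xi,\zeta_\xi)\ge c_0\|\nabla_\xi\zeta_\xi\|^2$ and $\|\zeta\|\le R^{-1}\|\bar\nabla\zeta\|$. Thus $\|\bar\nabla\zeta\|\le o(1)+C/R$. The frequencies $|\xi|\le R$ are covered by the first claim, and $R$ is arbitrary.
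\end{proof}

\begin{lemma}[H-measures]\label{lem:H}
Along a subsequence there are finite measures $\mu_{\mathfrak q}$ on $Q\times S^2$, depending linearly on the quadratic form $\mathfrak q$ on $\R^{3\times4}$, and a positive semidefinite matrix-valued measure $m$ on $Q\times S^2$, such that
\[
\sum_{\xi\ne0}a\big(\tfrac\xi{|\xi|}\big)\int_\R\mathfrak q(\nabla_\xi w_\xi)\dd z\to\int\eta^2a\dd\mu_{\mathfrak q},\qquad
\pi\sum_{\xi\ne0}a\big(\tfrac\xi{|\xi|}\big)|\xi|\operatorname{Re}(s_\xi\otimes\bar s_\xi)\to\int\eta^2a\dd m
\]
for all $\eta\in C_c^\infty(Q)$ and $a\in C(S^2)$. Write $\mathbf T^\alpha_\beta$, $\mathbf P_\beta$ and $\sigma$ for the measures that belong to $\mathfrak t^\alpha_\beta$, $\mathfrak p_\beta$ and $|\cdot|^2$. Then $m$ is even in $\xi$, and
\begin{gather}
|\mathbf T|+|\mathbf P|+\tr m\le C\sigma,\label{dom}\\
\mathbf T^\alpha_\beta=S^\alpha_\beta(\xi):m,\qquad\mathbf P_\beta=-\xi_\beta\,\partial_\omega L(\xi):m\qquad\text{on }Q\times(\OO\cap S^2).\label{const}
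\end{gather}
If $v\in C(\overline Q;\R^2)$ is everywhere subsonic and $V=(1,v)$, then on all of $Q\times S^2$
\begin{equation}\label{lower}
\mathbf T^0_\beta V^\beta\ge\Psi_v(k):m+c_0(\xi\cdot V)^2\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The sequences $U_\eps:=\Lambda^{-1/2}\bar\nabla u_\eps$ and $\Lambda^{-1/2}|D|^{1/2}\ph_\eps$ are bounded in $L^2$. By \eqref{nolong}, multiplying them by $\eta$ gives $\bar\nabla w$ and $|D|^{1/2}[w]$ up to errors that vanish in $L^2$. The second sequence tends weakly to zero, and $m$ is $\pi$ times the real part of its H-measure \cite[Theorem~1.1]{Tar}.

The first sequence has values in the Hilbert space $L^2(\R)$. The construction in \cite{Tar,Ger} applies once the commutators $[a(D),\eta']$, with $a$ and $\eta'$ smooth, send $\eta U_\eps$ to zero in $L^2$. These commutators are bounded from $H^{-1}(\T^3;L^2(\R))$ to $L^2$. By Lemma~\ref{lem:local}, $\eta U_\eps\to0$ in the former space. This gives the measures $\mu_{\mathfrak q}$.

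Evenness follows from $s_{-\xi}=\bar s_\xi$, and \eqref{dom} from $|\xi||s_\xi|^2\le C\|\nabla_\xi w_\xi\|^2$. Lemma~\ref{lem:local} and \eqref{fluxes} give \eqref{const}. For constant $v$, inequality \eqref{lower} follows from Lemma~\ref{lem:frame}. The densities with respect to $\sigma$ therefore satisfy it almost everywhere, simultaneously for a countable dense set of velocities in the range of $v$. By continuity we may insert $v(y)$.
\end{proof}

\subsection{The varifold of dislocations}

So far the lattice has been used only for compactness. We now show how it constrains $m$.

\begin{proposition}[Lattice structure]\label{prop:varifold}
There is a nonnegative measure $\V$ on $Q\times\B'\times S^2$, invariant under $(b,\xi)\mapsto(-b,-\xi)$, such that
\begin{equation}\label{structure}
D\ph=\langle b\otimes\xi\,\V\rangle,\qquad m':=m-\sum_{b\in\B'}b\otimes b\;\V(\cdot,b,\cdot)\ge0 .
\end{equation}
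\end{proposition}

\begin{proof}
\emph{Step 1 (the distribution of blow-ups).} Let $\varpi(h)=(1+|h|)^{-5}$. Let $\mathcal X$ be the complete separable metric space of measurable maps $g:\R^3\to\B$, modulo constants, with
\[
\|g\|:=\iint|g(h)-g(h')|\,\varpi(h)\varpi(h')\dd h\dd h'<\infty .
\]
Put $g_{y,r}(h):=\tilde\ph_\eps(y+rh)$. Choose $\theta_\eps:(0,\infty)\to[0,1]$, supported in $[\eps\Lambda,\Lambda^{-1}]$, with $|r\theta_\eps'(r)|\le\Lambda^{-1/2}$ and $\Lambda^{-1}\int\theta_\eps\dd r/r\to1$. Define measures $\PP_\eps$ on $\T^3\times\mathcal X$ by
\[
\int F\dd\PP_\eps:=\frac1\Lambda\int_0^\infty\!\!\int_{\T^3}F(y,g_{y,r})\dd y\;\theta_\eps(r)\frac{\dd r}{r^2}.
\]
By \eqref{round} and \eqref{trace}, for all $a\in\R^3$,
\begin{equation}\label{incr}
I_\eps(a):=\frac1\Lambda\int_{\eps\Lambda}^\infty\int_{\T^3}|\delta_{ra}\tilde\ph_\eps|+|\delta_{ra}\tilde\ph_\eps|^2\dd y\frac{\dd r}{r^2}\le C\big(|a|+\Lambda^{-1}\big).
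\end{equation}
For each fixed $\eps$ we have $I_\eps(a)\to0$ as $a\to0$. Since $\eps$ runs through a null sequence, it follows that $\iota(\rho):=\sup_\eps\sup_{|a|\le\rho}I_\eps(a)\to0$ as $\rho\to0$. By Fubini's theorem and \eqref{incr}, the measures $\|g\|\PP_\eps$ have bounded mass.

\emph{Step 2 (tightness).} We claim that $\|g\|\PP_\eps$ is tight on $\T^3\times(\mathcal X\setminus\{0\})$. Choose $\rho_l$ with $\iota(\rho_l)\le4^{-l}$ and set
\[
\Phi(g):=\iint|g(h)-g(h')|^2\varpi(h)\varpi(h')\dd h\dd h'+\sum_{l\ge1}2^l\int\fint_{B_{\rho_l}}|\delta_ag(h)|^2\dd a\;\varpi(h)\dd h .
\]
Then $\int\Phi\dd\PP_\eps\le C$. On a sublevel set of $\Phi$, suitable representatives are bounded in $L^2(\varpi\dd h)$ and uniformly approximated by their local averages. Hence these sets are relatively compact in $\mathcal X$. Since $\|g\|\le C\Phi^{1/2}$, we have $\int_{\{\Phi>R\}}\|g\|\dd\PP_\eps\le CR^{-1/2}$.

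It remains to exclude loss of mass at $g=0$. Fix $R>1$ and $\rho<1$. If $\|g\|<\delta$ with $\delta=\delta(R,\rho)$ small, then $g$ has a representative for which $\{g\ne0\}\cap B_{R+1}$ has measure less than $\frac12|B_\rho|$. For this representative,
\[
|g(h)|\le2\fint_{B_\rho}|\delta_ag(h)|\dd a\qquad\text{for }h\in B_R .
\]
We use this bound for the part of $\|g\|$ that comes from $B_R\times B_R$, and \eqref{incr} for the rest. The result is
\[
\int_{\{\|g\|<\delta\}}\|g\|\dd\PP_\eps\le C\iota(\rho)+C/R,
\]
which proves the claim. By Prokhorov's theorem there are a subsequence and a measure $\PP$ on $\T^3\times(\mathcal X\setminus\{0\})$ such that $\int F\dd\PP_\eps\to\int F\dd\PP$ for all continuous $F$ with $|F|\le C\|g\|$. For continuous $F\ge0$ we have $\liminf\int F\dd\PP_\eps\ge\int F\dd\PP$.

\emph{Step 3 (invariances).} Since $g_{y,r}(\cdot+a)=g_{y+ra,r}$ and $r\le\Lambda^{-1}$, the measure $\PP$ is invariant under translations of $g$ at fixed $y$. Moreover $g_{y,r}(2\,\cdot)=g_{y,2r}$ and $|\theta_\eps(r/2)-\theta_\eps(r)|\le\Lambda^{-1/2}$. A change of variables and \eqref{incr} give, for continuous $F$ with $|F|\le C\|g\|$,
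\begin{equation}\label{scale}
\int F(y,g(2\,\cdot))\dd\PP=2\int F(y,g)\dd\PP .
\end{equation}

\emph{Step 4 (blow-ups are planar jumps).} Let $\chi\in C_c(\R^3)$ be a probability density and put
\[
\vartheta(a):=\iint1_{\{g(h+a)\ne g(h)\}}\,\chi(h)\dd h\dd\PP .
\]
The inner integral is a Lipschitz function of $g$ because $\B$ is discrete, so $\vartheta(a)$ is finite. By translation invariance, $\vartheta$ does not change when $\chi$ is convolved with another such density. It is therefore independent of $\chi$, and \eqref{scale} gives $\vartheta(2a)=2\vartheta(a)$. Thus the nonnegative function
\[
1_{\{g(h+a)\ne g(h)\}}+1_{\{g(h+2a)\ne g(h+a)\}}-1_{\{g(h+2a)\ne g(h)\}}
\]
has integral zero. It follows that $\PP$-almost every $g$ satisfies
\[
g(h+a)\in\{g(h),\,g(h+2a)\}\qquad\text{for almost all }(h,a).
\]

Let $E$ be a level set of such a $g$, or the complement of a level set. Then almost every $h$ with $(1_E*1_E)(2h)>0$ belongs to $E$. If $h_1,h_2$ are density points of $E$, the convolution is positive near $h_1+h_2$. So a neighborhood of their midpoint lies in $E$ up to a null set. Hence the set of density points of $E$ is open and convex.

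As this holds for a level set and for its complement, every nontrivial level set is a half-space. Three half-spaces cannot be pairwise disjoint. Therefore $g=b\,1_{\{\xi\cdot h>\tau\}}$ modulo constants, where $(b,\xi,\tau)\in\B'\times S^2\times\R$ is unique up to a common sign. We lift $\PP$ to these parameters, giving half the mass to each sign. Translations act by $\tau\mapsto\tau-\xi\cdot a$, so the lift has the form $\dd\V(y,b,\xi)\dd\tau$. We restrict $\V$ to $y\in Q$.

\emph{Step 5 (the first moment).} For $\eta\in C_c^\infty(Q)$ take $F=\eta(y)\int\delta_ag\,\chi\dd h$. Moving the difference onto $\eta$ and using $\tilde\ph_\eps\to\ph$ in $L^1$ gives $\int F\dd\PP_\eps\to-\int\ph\,(a\cdot\nabla\eta)\dd y$. Integrating in $\tau$ gives $\int F\dd\PP=\int\eta\,b\,(\xi\cdot a)\dd\V$. This is the first part of \eqref{structure}.

\emph{Step 6 (the second moment).} Let $q\in\R^3$, let $a\in C^\infty(S^2)$ be real and even, and let $\chi_0\in C_c^\infty(0,\infty)$ be real with $\int\chi_0^2\,r^{-2}\dd r=1$. Let $K$ be the Schwartz function with $\hat K(\xi)=a(\xi/|\xi|)\chi_0(|\xi|)$. It has mean zero, so $F:=\eta(y)^2|\int K\,q\cdot g\dd h|^2$ is continuous. Plancherel's theorem in one variable gives
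\[
\int_\R\Big|\int_{\{\xi\cdot h>\tau\}}K\dd h\Big|^2\dd\tau=\frac1{2\pi}\int_\R|\hat K(r\xi)|^2\frac{\dd r}{r^2}=\frac{a(\xi)^2}\pi .
\]
Hence $\pi\int F\dd\PP=\int\eta^2a^2(q\cdot b)^2\dd\V$. On the other hand,
\[
\|\eta\,\hat K(rD)\tilde\ph_\eps-\hat K(rD)(\eta\ph_\eps)\|_{L^2(\T^3)}^2\le C\Lambda(\eps+r^2),
\]
and the integral of the right-hand side against $\Lambda^{-1}\theta_\eps r^{-2}\dd r$ is $O(\Lambda^{-1})$. Since $\theta_\eps\le1$, we conclude that
\[
\limsup_{\eps\to0}\pi\int F\dd\PP_\eps\le\lim_{\eps\to0}\pi\sum_\xi|q\cdot s_\xi|^2\int_0^\infty|\hat K(r\xi)|^2\frac{\dd r}{r^2}=\int\eta^2a^2\dd(q\cdot mq).
\]
Thus $\int\eta^2a^2(q\cdot b)^2\dd\V\le\int\eta^2a^2\dd(q\cdot mq)$. Both measures are even in $\xi$, so $m'\ge0$.
\end{proof}

\subsection{The limiting balance law}

\begin{theorem}\label{thm:general}
Let $t_*>0$ be arbitrary and let $u_\eps$ be weak solutions of \eqref{PN} whose data satisfy \eqref{data}. Along a subsequence, $\ph_\eps\to\ph$ in $C([0,t_*];L^1)$ with $\ph\in BV(Q;\B)$, and weakly as measures
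\[
T_\eps\rightharpoonup T=\langle\mathbf T\rangle+\lambda\,\mathrm{Id},\qquad P_\eps\rightharpoonup P=\langle\mathbf P\rangle,\qquad(T_\eps)^0_\beta(0)\rightharpoonup\mathfrak e_\beta,
\]
where $\lambda\ge0$. There is a varifold $\V$ for which \eqref{dom}--\eqref{structure} hold. For all $V\in C_c^\infty([0,t_*)\times\T^2;\R^3)$,
\begin{equation}\label{limitbalance}
\int_Q\partial_\alpha V^\beta\dd T^\alpha_\beta-\gamma\int_QV\cdot\dd P+\int_QV^\beta f\cdot\dd\partial_\beta\ph+\int_{\T^2}V^\beta(0)\dd\mathfrak e_\beta=0 .
\end{equation}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:compact}, Lemma~\ref{lem:H} and Proposition~\ref{prop:varifold}. Let $\lambda$ be a weak limit of $W(\ph_\eps)/(\eps\Lambda)$. Taking $a=1$ in Lemma~\ref{lem:H} identifies $T$ and $P$ in $Q$. No mass concentrates at $t=0$ or $t=t_*$, since $\E_\eps\le C\Lambda$ at all times. Passing to the limit in Lemma~\ref{lem:balance} and integrating the force term by parts gives \eqref{limitbalance}.
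\end{proof}

\section{Convergence to the line-tension dynamics}

\subsection{Well-prepared data}

\begin{definition}[Well-prepared data]
Let $\ph_*$ be a stable classical solution. The data $(u^0_\eps,u^1_\eps)$ are \emph{well-prepared} if \eqref{data} holds with $\ph^0=\ph_*(0)$ and
\[
(T_\eps)^0_\beta(0)\rightharpoonup(S_{b_*})^0_\beta(n)\,\mathcal H^1|_{\Gamma_0}\qquad\text{for }\beta=0,1,2 .
\]
\end{definition}

Thus energy and pseudomomentum have to be those of the moving lines, up to errors $o(\Lambda)$.

\begin{proposition}\label{prop:prepared}
Every stable classical solution admits well-prepared data.
\end{proposition}

\begin{proof}
Let $q$ be smooth, with $q=0$ on $(-\infty,-1]$ and $q=1$ on $[1,\infty)$, and put $q_\eps=q(\cdot/\eps)$. Define $\ph^0_\eps$ by replacing each jump $b_*1_{\{d>0\}}$ of $\ph_*(0)$ with $b_*q_\eps(d)$. Its misfit energy is $O(1)$.

Let $K$ be an even Schwartz function on $\R$ with $\hat K$ real, compactly supported and equal to $1$ on $[-1,1]$. Put $g_\eps:=q_\eps-K*q_\eps$. Then
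\[
\hat g_\eps(\tau)=\frac{(1-\hat K(\tau))\,\widehat{q'}(\eps\tau)}{i\tau},\qquad\int_\R|\tau||\hat g_\eps|^2\dd\tau=2\Lambda+O(1).
\]
In tubular coordinates $(\ell,d)$ around $\Gamma_0$, define the real vector field
\[
\tilde u_\eps(\ell,d,z):=\frac1{2\pi}\int_\R e^{i\tau d}\,\hat g_\eps(\tau)\,(G_{\tau n(\ell)}b_*)(z)\dd\tau .
\]
Its jump is $g_\eps(d)b_*$. On each half-line $G_nb_*$ is an $H^1$ solution of a linear ODE with constant coefficients, so it decays exponentially with all its derivatives. Let $U_\eps:=(\partial_d\tilde u_\eps\otimes n,\partial_z\tilde u_\eps)$. By Plancherel's theorem and the scaling of $G$,
\[
\|\tilde u_\eps\|^2+\|\partial_\ell\tilde u_\eps\|^2+\|d\,U_\eps\|^2\le C\int_1^\infty\frac{\dd\tau}{\tau^3},\qquad\|U_\eps\|^2\le C\Lambda,
\]
where the norms are those of $L^2(\dd d\dd z)$. By \eqref{fluxes},
\[
\iint\mathfrak t^0_\beta(U_\eps)\dd d\dd z=\Lambda\,(S_{b_*})^0_\beta(n)+O(1).
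\]

Let $\chi(d)$ be a cut-off that equals $1$ near $d=0$ and is supported in the tubular neighborhood. Set
\[
u^0_\eps:=\chi\tilde u_\eps+e^{-z}1_{\{z>0\}}\big(\ph^0_\eps-\chi g_\eps b_*\big),\qquad u^1_\eps:=-c\,\chi\,\partial_d\tilde u_\eps .
\]
The expression in parentheses is bounded in $C^1$. Hence $[u^0_\eps]=\ph^0_\eps$, the data are bounded in $L^2\times H^{-1}$, and $(u^1_\eps,\nabla u^0_\eps)-\chi U_\eps$ is bounded in $L^2$. The bound on $d\,U_\eps$ shows that the densities divided by $\Lambda$ concentrate on $\{d=0\}$. This gives the required limits.
\end{proof}

\subsection{Convergence of (PN) to (LT)}

\begin{theorem}\label{thm:main}
Let $\ph_*$ be a stable classical solution of \eqref{LT} on $[0,t_*]$, and let $u_\eps$ be weak solutions of \eqref{PN} with well-prepared data. Then, as $\eps\to0$:
\begin{enumerate}
\item[(i)] $\ph_\eps\to\ph_*$ in $C([0,t_*];L^1(\T^2))$;
\item[(ii)] $T_\eps\rightharpoonup S_{b_*}(n)\,\mathcal H^1|_{\Gamma_t}\dd t$ weakly as measures;
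\item[(iii)] for every $\delta>0$, the energy at distance more than $\delta$ from $\Gamma_t\times\{0\}$, integrated over $(0,t_*)$, is $o(\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to identify the limits along a subsequence as in Theorem~\ref{thm:general}.

\emph{Step 1 (the moving frame and the calibration).} Extend $\bar v$ and $\bar p$ from Lemma~\ref{lem:uniform} to a tubular neighborhood of $\Sigma$, constantly along spatial normals. Let $\theta\in C^\infty(\overline Q;[0,1])$ be supported in this neighborhood, with $\theta=1-d^2$ near $\Sigma$ and $\theta<1$ off $\Sigma$. Put
\[
v:=\theta\bar v,\qquad V:=(1,v),\qquad p:=\theta\bar p .
\]
Then $v$ is subsonic everywhere and $V$ is tangent to $\Sigma$. On $\overline Q\times\B'\times S^2$, let $\Delta$ be the minimum of $1$ and the distance to
\[
\mathcal N:=\{(y,b,\xi):y\in\Sigma,\ (b,\xi)=\pm(b_*(y),N(y))\}.
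\]
We claim that
\begin{equation}\label{gap}
\psi_v(b,k)-b\cdot pk\ge0,\qquad\psi_v(b,k)-b\cdot pk+|b|^2(\xi\cdot V)^2\ge c_0|b|^2\Delta^2 .
\end{equation}
Indeed, $\psi_v\ge\psi_{\bar v}$ by Lemma~\ref{lem:symbol}, so that
\[
\psi_v-b\cdot pk\ge\theta(\psi_{\bar v}-b\cdot\bar pk)+(1-\theta)\psi_v .
\]
Together with \eqref{uniform} this gives the first inequality. It also gives the second one for large $|b|$, because $|k|+(\xi\cdot V)^2\ge c_0$ on $S^2$. For the finitely many other $b$, the left-hand side of the second inequality is continuous and vanishes only on $\mathcal N$. Near $\mathcal N$ it is at least $c_0\big(d^2+|k/|k|\mp\nu|^2+(\xi\cdot V)^2\big)$, which is comparable to $\Delta^2$.

\emph{Step 2 (the relative energy identity).} Define the $\mathcal S$-valued fields $Z^0:=0$, $Z^i:=pe_i$ for $i=1,2$, and $A^{\alpha\beta}:=V^\alpha Z^\beta-Z^\alpha V^\beta$. Consider the measures
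\begin{align*}
H&:=T^0_\beta V^\beta-Z^\beta\cdot\partial_\beta\ph,\\
\mathcal R&:=T^\alpha_\beta\,\partial_\alpha V^\beta-\gamma P\cdot V+\big(V^\beta f-\partial_\alpha A^{\alpha\beta}\big)\cdot\partial_\beta\ph .
\end{align*}
Let $\chi\in C_c^\infty([0,t_*))$. By antisymmetry $\partial_\beta\partial_\alpha(\chi A^{\alpha\beta})=0$, and therefore
\[
\int_Q\partial_\alpha(\chi A^{\alpha\beta})\cdot\dd\partial_\beta\ph=-\chi(0)\int_{\Gamma_0}b_*\cdot p\nu\dd\mathcal H^1 .
\]
We subtract this from \eqref{limitbalance}, applied with $\chi V$. On $\Gamma_0$ we have $n\cdot V=0$, and so $(S_{b_*})^0_\beta(n)V^\beta=L_{b_*}(n)=b_*\cdot p\nu$. The initial terms cancel because the data are well-prepared. We obtain
\begin{equation}\label{relative}
\int_Q\chi'\dd H+\int_Q\chi\dd\mathcal R=0 .
\end{equation}

\emph{Step 3 (coercivity).} By \eqref{lower} and \eqref{structure},
\[
H\ge\big\langle(\psi_v(b,k)-b\cdot pk)\V\big\rangle+\langle\Psi_v(k):m'\rangle+c_0\langle(\xi\cdot V)^2\sigma\rangle+\lambda .
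\]
By \eqref{dom}, the measure $C\sigma$ dominates $\tr m'+\sum_b|b|^2\V(\cdot,b,\cdot)$. Using \eqref{gap} and $\Psi_v(k)\ge c_0|k|$ on $\mathcal S$, we get
\begin{equation}\label{coercive}
H\ge c_0\Big(\langle|b|^2\Delta^2\V\rangle+\langle\tr m'\rangle+\langle(\xi\cdot V)^2\sigma\rangle+\lambda\Big).
\end{equation}

\emph{Step 4 (the error is quadratic).} Choose $\delta_0>0$ so small that $\mathcal K:=\{(y,\xi):|\xi\cdot V(y)|\le\delta_0\}$ is a compact subset of $\overline Q\times(\OO\cap S^2)$. For $\xi\in\OO$ define
\[
\mathfrak r(y,b,\xi):=(S_b)^\alpha_\beta(\xi)\,\partial_\alpha V^\beta-\xi_\beta\,b\cdot\partial_\alpha A^{\alpha\beta}+(\xi\cdot V)\big(\gamma\,\partial_\omega L_b(\xi)+f\cdot b\big).
\]
We claim that
\begin{equation}\label{quadratic}
|\mathfrak r(y,b,\xi)|\le C|b|^2\Delta^2\qquad\text{for }(y,\xi)\in\mathcal K,\ b\in\B'.
\end{equation}
This is clear away from $\mathcal N$. Since $\mathfrak r(y,-b,-\xi)=\mathfrak r(y,b,\xi)$, it remains to take $b=b_*$ near one component of $\Sigma$. We have to show that $\mathfrak r$ and its first derivatives vanish on the conormal set $\mathcal C:=\{(y,\tau n(y)):y\in\Sigma,\ \tau>0\}$.

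Put
\[
X:=(0,p^\top b)+\partial_\omega L_b(\nabla_yd)\,V,\qquad E(y,\xi):=L_b(\xi)-X(y)\cdot\xi .
\]
By \eqref{uniform}, $\bar p^\top b=(\nabla_kL_b-\bar v\,\partial_\omega L_b)(\nabla_yd)$. Thus $X$ differs from $\nabla L_b(\nabla_yd)$ by $d^2$ times a smooth field. By homogeneity of $L_b$, the function $E$ and its first derivatives vanish on $\mathcal C$. Inserting the definitions gives
\[
(S_b)^\alpha_\beta V^\beta-\xi_\beta\,b\cdot A^{\alpha\beta}=E\,V^\alpha-(\xi\cdot V)\,\partial_{\xi_\alpha}E .
\]
We take the divergence in $y$ at fixed $\xi$ and find
\[
\mathfrak r=E\dv V+\Big(V\cdot\nabla_yE-\nabla_y(\xi\cdot V)\cdot\nabla_\xi E\Big)+(\xi\cdot V)\Big(\dv X+\gamma\,\partial_\omega L_b(\xi)+f\cdot b\Big).
\]
The first term vanishes to second order on $\mathcal C$. The second is the derivative of $E$ along the cotangent lift of $V$. This lift is tangent to $\mathcal C$ because $V$ is tangent to $\Sigma$, so the second term also vanishes to second order. In the third term both factors vanish on $\mathcal C$, the first by tangency and the second by \eqref{LT}. This proves \eqref{quadratic}.

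\emph{Step 5 (Gronwall's argument).} We express $\mathcal R$ through $\mathbf T$, $\mathbf P$, $\V$ and $\lambda$. By \eqref{dom} and \eqref{structure}, the contribution from outside $\mathcal K$ is bounded by $C\langle(\xi\cdot V)^2\sigma\rangle$. By \eqref{const} and \eqref{structure}, the contribution from $\mathcal K$ is $\langle1_{\mathcal K}\,\mathfrak r\,\V\rangle$ plus a measure bounded by $C\langle\tr m'\rangle$. The remaining term is $\lambda\dv V$. Hence \eqref{coercive} and \eqref{quadratic} give $|\mathcal R|\le C_1H$ for some constant $C_1$.

In \eqref{relative} take $\chi=e^{-(C_1+1)t}\chi_0$ with $\chi_0\ge0$ nonincreasing. This gives $\int\chi\dd H\le0$. Since $H\ge0$, it follows that $H=0$.

\emph{Step 6 (identification of the limit).} By \eqref{coercive} we have $\lambda=0$ and $m'=0$. The measure $\V$ is carried by $\mathcal N$, and $\sigma$ is carried by $\{\xi\cdot V=0\}\subset\mathcal K$. Thus $\ph$ is locally constant in $Q\setminus\Sigma$. The flow of $V$ connects every point of this set to $\{t=0\}$ without meeting $\Sigma$. Since $\ph(0)=\ph_*(0)$, we get $\ph=\ph_*$, which is (i).

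Now \eqref{structure} gives $\langle\V\rangle=\mathcal H^2|_\Sigma$, and \eqref{const} gives $T=S_{b_*}(N)\mathcal H^2|_\Sigma$. This is (ii), by homogeneity.

Finally, fix $\eta\in C_c^\infty(Q)$. As $\sigma$ is carried by $\mathcal K$, the frequencies outside a closed subsonic cone carry no energy in the limit. By Lemma~\ref{lem:local} we may discard bounded frequencies and replace the remaining $w_\xi$ by $G_\xi s_\xi$. It follows that $\sigma\le C\tr m$, so $\langle\sigma\rangle$ is carried by $\Sigma$. By scaling, the fraction of $\|\nabla_\xi G_\xi s\|^2$ that lies in $\{|z|>\delta/2\}$ tends to zero uniformly as $|\xi|\to\infty$ in the cone. Times near $0$ and $t_*$ are controlled by $\E_\eps\le C\Lambda$. Together with $\lambda=0$, this proves (iii).
\end{proof}

Combining the theorem with Propositions~\ref{prop:iso}, \ref{prop:local} and \ref{prop:prepared} gives a statement with hypotheses on the initial state only.

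\begin{corollary}
Let $\C$ be isotropic and $\B\subset\R^2\times\{0\}$. Consider an initial slip that jumps by shortest lattice vectors across finitely many disjoint smooth embedded closed curves, and a smooth normal velocity with $|c|<c_*$. Then \eqref{LT} has a local classical solution and well-prepared data exist. For all such data, the conclusions of Theorem~\ref{thm:main} hold on every interval $[0,t_*]$ on which the solution remains classical with $|c|<c_*$.
\end{corollary}

\begin{remark}[Scope]
Theorem~\ref{thm:general} holds through collisions, junction formation and loss of stability, but we do not claim that it determines the motion in these situations. Theorem~\ref{thm:main} does not cover networks with nodes and gives no rate of convergence. We have shown that the stability condition is sufficient, not that it is necessary.
\end{remark}

\end{document}
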